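\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\e{\varepsilon}\def\p{\partial}
\def\S{\mathcal S}\def\Q{\mathcal Q}\def\C{\mathcal C}\def\L{\mathcal L}
\def\<{\langle}\def\>{\rangle}
\def\dist{{\rm dist}}\def\supp{{\rm supp}}\def\Ric{{\rm Ric}}

\title{\bf Global weak wave maps into a generic compact Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a compact Riemannian manifold and let $n\ge3$. We prove that the wave map
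equation from $\R^{1+n}$ to $N$ has global weak solutions of bounded energy for all data
of finite energy, provided that along no geodesic of $N$ the eigenvalues of the Jacobi
operator are constant and non-negative. This holds for an open and dense set of metrics on
every compact manifold of dimension at least two, and for every metric of negative Ricci
curvature. Earlier existence theorems in these dimensions needed a homogeneous target.
\end{abstract}

\section{Introduction}

Let $N\subset\R^L$ be a compact Riemannian manifold without boundary, with second
fundamental form $A$. We study the Cauchy problem for wave maps
$u:[0,\infty)\times\R^n\to N$,
\begin{equation}\label{wm}
\Box u=A(u)(\p^\alpha u,\p_\alpha u),\qquad (u,\p_tu)|_{t=0}=(u_0,u_1).
\end{equation}
Here $\Box=\p^\alpha\p_\alpha=\Delta-\p_t^2$. Writing $\p u=(\p_tu,\nabla u)$, the energy is
$E_u(t)=\frac12\|\p u(t)\|_{L^2}^2$. For $n\ge3$ smooth solutions may blow up in finite
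time \cite{Sh,CST}, so one asks for global weak solutions with data of finite energy.

Shatah \cite{Sh} constructed such solutions when $N$ is a sphere. Freire \cite{F}
extended this to compact homogeneous spaces, see also Zhou \cite{Z}. For $n=2$, M\"uller
and Struwe \cite{MS} treated every compact target, using the weak compactness theorem of
Freire, M\"uller and Struwe \cite{FMS}. For $n\ge3$ and a general target the question has
remained open, and it is recorded as such in the recent work of Geng and Wang \cite{GW}. We
refer to \cite{SS} for background, to \cite{W} for non-uniqueness of weak solutions into
spheres, and to \cite{St} for weak-strong uniqueness under the energy inequality.

There are two difficulties. The first is that the right side of \eqref{wm} is quadratic in
$\p u$, so it need not pass to weak limits. For a homogeneous target the equation can be
rewritten as a system of conservation laws, which do pass to the limit, but a general
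target has no Killing field. The second is that no analogue is known of the monotonicity
formula which controls concentration for the harmonic map heat flow \cite{CS}.

To build approximate solutions we use the penalization by which Chen and Ye \cite{CY}, building on Chen and
Struwe \cite{CS}, solve backward stochastic differential equations with values in an
arbitrary compact manifold. They pose the equation in the ambient space, extend the
geometric terms by a cut-off, and replace the constraint by a truncated squared distance,
whose gradient is invisible in tangential directions. A monotonicity formula then shows
that the limit solves the equation. For wave maps, the same penalization gives a limit which
solves the equation up to a tangential measure, the \emph{residual}. In this paper we do
not show that the residual vanishes. We cancel it, by inserting small time-periodic
structures. This gives global weak solutions for generic targets in every dimension
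$n\ge3$, see Theorems \ref{t1} and \ref{t2}.

We add some comments on the results.
\begin{itemize}
\item[(1)] The only hypothesis is Assumption \ref{as}. It holds for an open and dense set
of metrics, and whenever $\Ric<0$ (Proposition \ref{gen}). So closed hyperbolic manifolds
are covered.

\item[(2)] The new ingredient is Proposition \ref{blocks}: a force of total size less than
one can hold in place a structure which exerts a force of size one on its surroundings.
Iterating this removes any integrable residual (Theorem \ref{t3}). Lattices of small cores
with capacity potentials come from Cioranescu and Murat \cite{CM}. The iteration is in the
spirit of convex integration \cite{DS}, which Wiedemann \cite{Wi} used to prove existence
for the Euler equations, and of Rivi\`ere's insertion of dipoles \cite{R}.

\item[(3)] Two things are not proved. We say nothing about non-homogeneous targets which
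violate Assumption \ref{as}, such as spheres of revolution. We also do not obtain the exact
energy inequality $E_u(t)\le E_u(0)$. Theorem \ref{t1} gives it up to a constant factor,
and Theorem \ref{t2} gives it up to an arbitrarily small error in the mean.
\end{itemize}

Section \ref{s2} collects preliminaries and Section \ref{s3} states the results. We prove
Theorem \ref{t3} in Section \ref{s4}, and deduce Theorems \ref{t1} and \ref{t2} in Section
\ref{s5}.

\section{Preliminaries and notation}\label{s2}

\subsection{The target in its ambient space}

Throughout, $n\ge3$, $d=\dim N\ge2$, and $N$ is smooth and isometrically embedded in
$\R^L$. Fix $\delta_0>0$ and a smooth compactly supported map $P:\R^L\to\R^L$ which is the
nearest point projection on $\{\dist(\cdot,N)\le2\delta_0\}$. Let $\Pi(p)$ be the
orthogonal projection onto $T_pN$. For $p\in N$ and $X\in T_pN$,
\begin{equation}\label{proj}
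DP(p)=\Pi(p),\qquad D^2P(p)(X,X)=D\Pi(p)[X]X=A(p)(X,X).
\end{equation}
The residual of an $N$-valued map $u$ is
$$\tau(u):=\Box u-A(u)(\p^\alpha u,\p_\alpha u).$$

\subsection{Geodesic coordinates}

Let $\omega=(p;e_1,\dots,e_d)$ be an orthonormal frame and $\gamma_\omega(s)=\exp_p(se_1)$.
Let $\omega_s=(\gamma_\omega(s);e_1(s),\dots,e_d(s))$ be the parallel transport of
$\omega$. The Jacobi operator $R_\omega(s)$ is the symmetric matrix
$\<{\rm Rm}(e_i(s),e_1(s))e_1(s),e_j(s)\>$, $2\le i,j\le d$, with the sign for which its
diagonal entries are sectional curvatures. The matrices $R_\omega$ and their derivatives are
uniformly bounded. Define
$$F_\omega(s,y):=\exp_{\gamma_\omega(s)}\Big(\sum_{i\ge2}y^ie_i(s)\Big),
\qquad (s,y)\in\R\times\R^{d-1}.$$
Near $y=0$ these are Fermi coordinates, and the metric has the smooth expansion
\begin{equation}\label{fermi}
g_{ss}=1-\<R_\omega(s)y,y\>+O(|y|^3),\quad g_{si}=O(|y|^2),\quad
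g_{ij}=\delta_{ij}+O(|y|^2).
\end{equation}

\begin{assumption}\label{as}
There is no frame $\omega$ for which all eigenvalues of $R_\omega(s)$ are non-negative and
independent of $s\in\R$.
\end{assumption}

\subsection{A chain rule}

\begin{lemma}\label{chain}
Let $u\in H^1_{\rm loc}$ be a vector-valued map on an open subset of $\R^{1+n}$ such that
$\Box u$ is a Radon measure. Then $|\Box u|$-almost every point is a Lebesgue point of $u$.
If $\Psi$ is smooth with bounded first and second derivatives, then
$$\Box\Psi(u)=D\Psi(u)\Box u+D^2\Psi(u)(\p^\alpha u,\p_\alpha u).$$
The same holds on $\R^n$ with $\Delta$ in place of $\Box$.
\end{lemma}
\begin{proof}
Let $K$ be a compact set of zero $H^1$-capacity. Take smooth $0\le\psi_k\le1$, equal to $1$
on $K$, with supports shrinking to $K$ and $\psi_k\to0$ in $H^1$. Then
$\Box u(K)=-\lim\int\p^\alpha u\,\p_\alpha\psi_k=0$. By inner regularity, $|\Box u|$ vanishes
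on Borel sets of zero capacity. The non-Lebesgue points of an $H^1$ function lie in such a
set \cite[Section 4.8]{EG}. By mollification, $\Box u$ may therefore be tested against
bounded, compactly supported $H^1$ functions. Test it against $\varphi D\Psi(u)$ with
$\varphi\in C_c^\infty$.
\end{proof}

Taking $\Psi=P$ gives $\tau(u)=\Pi(u)\Box u$ for $N$-valued $u$. So the residual is tangent
to $N$.

\subsection{Further notation}

We write $Q(\phi)=\p^\alpha\phi\,\p_\alpha\phi$ and $\Omega=(0,\infty)\times\R^n$. The total
variation of a measure $\nu$ is $\|\nu\|$, its singular part is $\nu^s$, and $\|\cdot\|_q$ is
the norm of $L^q(\R^n)$. Unless stated otherwise, $C$ depends only on $N$ and $n$.

\section{Main theorems and their consequences}\label{s3}

\subsection{Weak solutions of the Cauchy problem}

We call $(u_0,u_1)$ \emph{data of finite energy} if $u_0:\R^n\to N$, $u_1\in T_{u_0}N$ a.e.,
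and $E_0:=\frac12(\|\nabla u_0\|_2^2+\|u_1\|_2^2)<\infty$.

\begin{definition}
Let $u\in H^1_{\rm loc}([0,\infty)\times\R^n;N)$, and let $\tau(u)$ be a measure on $\Omega$
which is finite on bounded sets. We say that $u$ \emph{has data} $(u_0,u_1)$ if its trace at
$t=0$ is $u_0$ and, for all $\varphi\in C_c^\infty([0,\infty)\times\R^n;\R^L)$,
\begin{equation}\label{weak}
\int_\Omega\varphi\cdot d\tau(u)=\int_{\R^n}u_1\cdot\varphi(0)
-\int_\Omega\big(\p^\alpha u\cdot\p_\alpha\varphi
+A(u)(\p^\alpha u,\p_\alpha u)\cdot\varphi\big).
\end{equation}
If moreover $\tau(u)=0$, then $u$ is a \emph{global weak solution} of \eqref{wm}.
\end{definition}

\begin{theorem}\label{t1}
Let $n\ge3$ and let Assumption \ref{as} hold. For all data of finite energy $E_0>0$,
problem \eqref{wm} has infinitely many global weak solutions with
$$\p u\in C([0,\infty);L^2(\R^n)),\qquad \sup_{t\ge0}E_u(t)\le CE_0 .$$
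\end{theorem}

If we give up the uniform bound in time, the constant can be taken close to one.

\begin{theorem}\label{t2}
Let $n\ge3$ and let Assumption \ref{as} hold. For all data of finite energy and every
$\e>0$, there are a global weak solution $u$ and a function $\eta$ with
$\|\eta\|_{L^2(0,\infty)}\le\e$ such that $E_u(t)^{1/2}\le E_0^{1/2}+\eta(t)$ for a.e.\ $t$.
\end{theorem}

\subsection{Removing a residual}

Let $\S_1$ be the class of maps $u:\Omega\to N$ such that $\p u\in L^2((0,T)\times\R^n)$ and
$\Box u\in L^1((0,T)\times\R^n)$ for all $T$. Let $\S_\infty\subset\S_1$ be the class with
$\p u\in C([0,\infty);L^2)$ and $\Box u\in C([0,\infty);L^1)$. In both classes set
$$\rho_u(t):=\|\tau(u)(t)\|_1 .$$

\begin{theorem}\label{t3}
Let $n\ge3$ and let Assumption \ref{as} hold. Let $j\in\{1,\infty\}$, let $v\in\S_j$ have
data $(u_0,u_1)$, and let $\e>0$. Then there are a global weak solution $u$ with the same
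data and a function $\eta$ with $\|\eta\|_{L^{2j}(0,\infty)}\le\e$ such that for a.e.\ $t$,
\begin{equation}\label{main}
\|\p(u-v)(t)\|_2\le C\rho_v(t)^{1/2}+\eta(t),\qquad\|(u-v)(t)\|_2\le\e .
\end{equation}
Moreover $u=v$ outside the $\e$-neighborhood of $\supp\,\tau(v)$. If $j=\infty$, then
$\p u\in C((0,\infty);L^2)$ and $\eta(t)\to0$ as $t\to0$.
\end{theorem}

In particular, the weak compactness known for $n=2$ \cite{FMS} fails for all these targets.

\begin{corollary}
Let $n\ge3$ and let Assumption \ref{as} hold. Every smooth $v:\Omega\to N$ which is
constant outside a compact subset of $\Omega$ is the limit in $L^\infty_tL^2_x$ of weak
solutions which have uniformly bounded energy and are constant outside a fixed compact set.
\end{corollary}
\begin{proof}
Apply Theorem \ref{t3} with $j=\infty$ and let $\e\to0$.
\end{proof}

\begin{remark}
The corollary is false if $N$ has a Killing field $K\ne0$, because the law
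$\p^\alpha\<\p_\alpha u,K(u)\>=0$ passes to weak limits. Such an $N$ does violate Assumption
\ref{as}: the orbit of $K$ through a maximum of $|K|$ is a geodesic whose Jacobi operator
has constant non-negative eigenvalues.
\end{remark}

\subsection{Targets which satisfy the assumption}

\begin{proposition}\label{gen}
Assumption \ref{as} holds if $\Ric<0$. On every compact manifold of dimension $d\ge2$, it
holds for a $C^\infty$-open and dense set of metrics.
\end{proposition}
\begin{proof}
The first claim follows from ${\rm tr}\,R_\omega=\Ric(\dot\gamma_\omega,\dot\gamma_\omega)$.
If metrics $g_k\to g$ violate the assumption with frames $\omega_k$, then $g$ violates it
with any limit of the $\omega_k$. This proves openness.

If the assumption fails, there is a vector $\xi\ne0$ such that
$$h_k(g,\xi):=(\nabla^k_{\xi,\dots,\xi}\Ric)(\xi,\xi)=0,\qquad k=1,\dots,2d .$$
The function $h_k$ depends only on the $(k+2)$-jet of $g$. It is affine in the derivatives
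of order $k+2$ and not constant in them, since it contains the term
$-\frac12|\xi|^2\p_\xi^{k+2}\,{\rm tr}_{\xi^\perp}g$. Hence $(h_1,\dots,h_{2d})$ is a
submersion in the jet of $g$. By compactness, $g$ lies in a finite-dimensional family of
metrics on which this map is a submersion at every point of a fixed sphere bundle. The
bundle has dimension $2d-1<2d$. By Sard's theorem, for almost every metric of the family the
$h_k$ have no common zero.
\end{proof}

\section{The proof of Theorem \ref{t3}}\label{s4}

A \emph{block} is a smooth map $(\phi,y):\R\times\R^n\to\R\times\R^{d-1}$ which is
$2\pi$-periodic in $t$ and satisfies
$$y=0,\qquad\phi=c|x|^{2-n}\qquad\text{for }|x|\ge r_0,$$
with some $c,r_0>0$. Its \emph{flux}, and its \emph{cost} at a frame $\omega$, are
$$\Phi:=c(n-2)|S^{n-1}|,\qquad
\C_\omega(\phi,y):=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{\R^n}|\tau(F_\omega(\phi,y))|\,dxdt .$$
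Where $y$ vanishes identically, $\tau(F_\omega(\phi,0))=\Box\phi\,\dot\gamma_\omega(\phi)$.
So $\C_\omega(\phi,0)=\Phi$ if $\Box\phi\le0$. We shall lower the cost by a transversal
perturbation.

Let $\phi,y$ be smooth and $2\pi$-periodic in $t$. Suppose that $y$ has compact support in
$x$ and that $f:=-\Box\phi>0$ on $\supp\,y$. With $R=R_\omega(\phi)$,
$R'=R_\omega'(\phi)$ and $\L y:=\Box y+Q(\phi)Ry$, define
\begin{equation}\label{Q}
\Q_\omega(\phi,y):=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{\R^n}
\Big(\frac{|\L y|^2}{f}+\big\<(fR-Q(\phi)R')y,y\big\>\Big)dxdt .
\end{equation}

\begin{lemma}\label{second}
If $(\phi,y)$ is a block with $f\ge0$ everywhere and $f>0$ on $\supp\,y$, then
$\C_\omega(\phi,\e y)=\Phi+\frac{\e^2}2\Q_\omega(\phi,y)+O(\e^3)$ as $\e\to0$.
\end{lemma}
\begin{proof}
In coordinates, the covariant components of the residual of a map $U$ are
$\tau_a=\p^\alpha(g_{ab}\p_\alpha U^b)-\frac12\p_ag_{bc}\,\p^\alpha U^b\p_\alpha U^c$. For
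$U=(\phi,\e y)$, \eqref{fermi} gives
\begin{align*}
\tau_s&=-f-\e^2\p^\alpha\big(\<Ry,y\>\p_\alpha\phi\big)
+\tfrac{\e^2}2Q(\phi)\<R'y,y\>+O(\e^3),\\
\tau_i&=\e(\L y)^i+O(\e^2),\\
|\tau|^2&=\tau_s^2(1+\e^2\<Ry,y\>)+\e^2|\L y|^2+O(\e^3).
\end{align*}
On $\supp\,y$ the function $f$ is bounded below, so we may expand the square root. Thus
$|\tau|$ equals $f$, plus $\e^2/2$ times the integrand of \eqref{Q}, plus a divergence, plus
$O(\e^3)$. Outside $\supp\,y$ we have $|\tau|=f$. Now integrate.
\end{proof}

We first find a negative direction for a one-dimensional model of \eqref{Q}. The model has a
free coupling constant $\beta$, which will be produced afterwards by a standing wave.

\begin{lemma}\label{model}
For every frame $\omega$ there are $s,\beta,\kappa\in\R$ and
$Y\in C_c^\infty(\R;\R^{d-1})$ such that, with $R$ and $R'$ evaluated at $s-\sigma^2/2$,
$$\Q_0:=\int_\R\Big(|Y''+(\sigma^2+\beta)RY+\kappa Y|^2
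+\big\<(R-(\sigma^2+\beta)R')Y,Y\big\>\Big)d\sigma<0 .$$
\end{lemma}
\begin{proof}
Let $\mu$ be a large parameter. Constants may depend on $\omega$ but not on $\mu$. By
Assumption \ref{as}, one of the following cases occurs.

\emph{Case 1: the eigenvalues of $R_\omega$ are not all constant.} Then some
${\rm tr}\,R_\omega^k$ has non-zero derivative at some point $s$. Hence the compression of
$R_\omega'(s)$ to an eigenspace of $R_\omega(s)$, with eigenvalue $\lambda$ say, has a unit
eigenvector $e$ with eigenvalue $\lambda'\ne0$. The vector $R_\omega'(s)e-\lambda'e$ is
orthogonal to this eigenspace, so it equals $(\lambda-R_\omega(s))\tilde e$ for some
$\tilde e$. With $e(\varsigma)=e+\varsigma\tilde e$ we get
$$R_\omega(s+\varsigma)e(\varsigma)=(\lambda+\lambda'\varsigma)e(\varsigma)+O(\varsigma^2).$$
Let $\chi$ be a cut-off supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put
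$$g=\exp(-\mu\sigma^2/2),\quad Y=\chi g\,e(-\sigma^2/2),\quad
\beta=2\mu^2/\lambda',\quad\kappa=\mu-\beta\lambda .$$
Since $g''=(\mu^2\sigma^2-\mu)g$, the leading terms cancel and
$$|Y''+(\sigma^2+\beta)RY+\kappa Y|\le C(1+\mu^2\sigma^4)g .$$
The square of the right side has integral at most $C\int g^2$. Moreover
$\beta\<R'Y,Y\>=2\mu^2(1+O(\sigma^2))g^2$. Therefore
$\Q_0=(-2\mu^2+O(\mu))\int g^2<0$.

\emph{Case 2: the eigenvalues are constant and the smallest one, $\lambda$, is negative.}
Let $\beta=-2\mu^2$. On $(-\mu,\mu)$ with Dirichlet conditions, consider
$$H_s:=-\p_\sigma^2-(\sigma^2+\beta)R+\beta\lambda
=-\p_\sigma^2+|\lambda|\sigma^2+(2\mu^2-\sigma^2)(R-\lambda).$$
All three terms on the right are non-negative. Let $\kappa_s$ be the lowest eigenvalue. As
the spectral gap of $R_\omega$ is constant, there is a smooth unit field $e$ with
$R_\omega e=\lambda e$ and $|e'|\le C$. Testing with $\chi(\sigma)e(s-\sigma^2/2)$ gives
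$0\le\kappa_s\le C$ for all $s$.

Choose $s$ to minimize the continuous function $\kappa_s+\mu^{-1}\sqrt{1+s^2}$, and let $Y$
be a normalized ground state of $H_s$. The function
$s'\mapsto\<H_{s'}Y,Y\>_{L^2}+\mu^{-1}\sqrt{1+s'^2}$ has a minimum at $s'=s$. Differentiating
it there gives
$$\Big|\int(\sigma^2+\beta)\<R'Y,Y\>\Big|\le\mu^{-1}.$$
From $\kappa_s\le C$ we also get $\int\<RY,Y\>\le\lambda+C\mu^{-2}$. With
$\kappa=\kappa_s-\beta\lambda$ the square in $\Q_0$ vanishes. So the integral defining
$\Q_0$, taken over $(-\mu,\mu)$, is at most $\lambda+C\mu^{-1}$.

It remains to truncate $Y$. Testing $H_sY=\kappa_sY$ with $\exp(\pm2\sigma)Y$ yields
$$\int\big|(\exp(\pm\sigma)Y)'\big|^2
+(|\lambda|\sigma^2-1-\kappa_s)\exp(\pm2\sigma)|Y|^2\le0 .$$
Hence $\int\exp(2|\sigma|)(|Y|^2+|Y'|^2)\le C$. Cutting off $Y$ in
$\mu-2\le|\sigma|\le\mu-1$ therefore changes the integral by $O(\mu^2\exp(-\mu))$. For large
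$\mu$ we obtain $\Q_0<0$.
\end{proof}

\begin{lemma}\label{negative}
For every frame $\omega$ there is a pair $(\phi,y)$ as in \eqref{Q} such that $\Box\phi$ is a
negative constant and $\Q_\omega(\phi,y)<0$.
\end{lemma}
\begin{proof}
Take $s,\beta,\kappa,Y$ from Lemma \ref{model}. Let $a>0$ be small and put
$$\sigma=ax_1,\quad b=2\sqrt{|\beta|},\quad\psi=\cos t\cos x_2,\quad
\phi=s-\sigma^2/2+ab\psi .$$
Then $f=a^2$ and $Q(\phi)=a^2(\sigma^2+b^2Q(\psi))$, where
$Q(\psi)=\frac12(\cos2t-\cos2x_2)$. Let $k^2=3-a^2\kappa$ and
$$y_0=\cos2t\,\sin x_2\,\cos kx_3\ \text{ if }\beta\ge0,\qquad
y_0=\cos2t\,\cos x_2\,\cos kx_3\ \text{ if }\beta<0 .$$
Then $\Box y_0=a^2\kappa y_0$ and
$$b^2Q(\psi)y_0=\beta y_0+y_* ,$$
where $y_*$ consists of modes with $(t,x_2)$-frequencies $(0,1)$, $(4,1)$ and $(2,3)$. On
these modes $\Box$ acts as multiplication by $-4$, $12$ and $-8$, up to $O(a^2)$. So
$\Box y_1=-y_*$ for a trigonometric polynomial $y_1$ which is bounded uniformly in $a$. Also
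$y_0y_*$ has mean zero. Set
$$y=Y(\sigma)y_0+a^2R_\omega(s-\sigma^2/2)Y(\sigma)y_1 .$$
Since $R_\omega(\phi)=R_\omega(s-\sigma^2/2)+O(a)$, and likewise for $R_\omega'$, we find
$$\L y=a^2\big(Y''+(\sigma^2+\beta)RY+\kappa Y\big)y_0+O(a^3).$$
Average the integrand of \eqref{Q} in $(t,x_2,x_3)$ and integrate it in $x_1$. The result is
$\frac a8(\Q_0+O(a))$. Fix $a$ so that this is negative.

Finally, multiply $y$ by $\chi(x'/\ell)$, where $x'=(x_2,\dots,x_n)$ and
$0\ne\chi\in C_c^\infty(\R^{n-1})$. As $\ell\to\infty$, $\ell^{1-n}\Q_\omega$ tends to
$\int\chi^2$ times the negative number above.
\end{proof}

\begin{proposition}\label{blocks}
There are $\theta<1$ and finitely many blocks such that, for every frame $\omega$, one of
them satisfies $\C_\omega\le\theta\Phi$.
\end{proposition}
\begin{proof}
The cost of a block is continuous in $\omega$ and the frame bundle is compact. So it suffices
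to find, for a given $\omega$, one block with $\C_\omega<\Phi$.

Choose $s_k\to\infty$ such that $\omega_{s_k}$ converges to a frame $\omega_*$, and take
$(\phi,y)$ from Lemma \ref{negative} for $\omega_*$. For large $k$,
$$\Q_\omega(s_k+\phi,y)=\Q_{\omega_{s_k}}(\phi,y)<0 .$$
Let $y$ be supported in $\{|x|<r_1\}$. Let $\chi(x)$ be a cut-off equal to $1$ for
$|x|\le r_1+1$ and to $0$ for $|x|\ge r_1+2$. Let $h$ be the Newtonian potential of a smooth
radial function which is positive on $\{r_1<|x|<r_1+3\}$ and zero elsewhere. Normalize it so
that $h=1$ on $\{|x|\le r_1\}$. Put $\tilde\phi=\chi\phi+s_kh$. For large $k$ we have
$\Box\tilde\phi\le0$ everywhere, and $\tilde\phi=s_k+\phi$ near $\supp\,y$. So
$(\tilde\phi,\e y)$ is a block, and Lemma \ref{second} gives $\C_\omega<\Phi$ for small $\e$.
\end{proof}

Next we insert many small copies of these blocks into a given map.

\begin{proposition}\label{step}
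There is $\theta_1<1$ with the following property. Let $u\in\S_j$ and $\e>0$. Let
$J,J'\subset(0,\infty)$ be compact intervals with $J$ in the interior of $J'$. Then there are
$u'\in\S_j$ and $\eta\ge0$, with $\supp\,\eta\subset J'$ and $\|\eta\|_{L^j}\le\e$, such that
for a.e.\ $t$,
\begin{gather*}
\rho_{u'}\le\rho_u+\eta,\qquad\rho_{u'}\le\theta_1\rho_u+\eta\ \text{ if }t\in J,\\
\|\p(u'-u)(t)\|_2^2\le C\rho_u+\eta,\qquad\|(u'-u)(t)\|_2\le\e .
\end{gather*}
Moreover $u'=u$ for $t\notin J'$, and outside the $\e$-neighborhood of $\supp\,\tau(u)$.
\end{proposition}
\begin{proof}
Write $f=\tau(u)$. We call a family of functions of $t$ \emph{negligible} if it tends to $0$
in $L^j(J')$.

{\bf Step (i): boxes.} Divide a large cube of $\R^n$ into cubes $K$ of small side $\ell$. For
each $K$, cover $J$ by consecutive intervals $I\subset J'$ of length $\ell$. Choose them so
that intervals belonging to different cubes have different endpoints. On the box $I\times K$
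let $\bar u$ and $\bar f$ be the means of $u$ and $f$. Let $p\in N$ be a nearest point to
$\bar u$, and write
$$\Pi(p)\bar f=-m\xi,\qquad m\ge0,\quad\xi\in T_pN,\quad|\xi|=1 .$$
Since $f=\Pi(u)f$ and $|u-p|\le2|u-\bar u|$,
$$|f+m\xi|+m|u-p|\le C\big(|f-\bar f|+|f||u-\bar u|\big).$$
Consider the following functions of $t$, where the sum and the maximum run over the boxes
with $t\in I$:
\begin{equation}\label{err1}
\sum\int_K\big(|f+m\xi|+m|u-p|\big)dx,\qquad\max m|K|,\qquad
\int_{\R^n\setminus\bigcup K}|f|\,dx .
\end{equation}
They are negligible as the large cube exhausts $\R^n$ and $\ell\to0$. For $j=1$ this follows
from the $L^1$ convergence of the means and dominated convergence. For $j=\infty$ it follows
in the same way, because $t\mapsto(u(t),f(t))$ is uniformly continuous on $J'$ with values in
$L^1_{\rm loc}\times L^1$. We fix the boxes so that \eqref{err1} and $\ell$ are as small as we
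need.

Choose $\zeta_I\in C_c^\infty(I;[0,1])$ equal to $1$ except very near the endpoints of $I$.
We say that the box is \emph{switching} at time $t\in I$ unless $\zeta_I=1$ near $t$. As the
endpoints are distinct, we can arrange that at most one box is switching at any time.

{\bf Step (ii): the perturbation.} We leave $u$ unchanged outside the boxes, and on boxes
with $m=0$. Fix a box with $m>0$. Take a frame $\omega$ at $p$ with $e_1=\xi$, and a block
$(\phi,y)$ for $\omega$ from Proposition \ref{blocks}. Divide $K$ into $M$ cubes of side $2h$,
with inscribed balls $B_h(x_i)$. The union $\mathcal B$ of these balls has volume
$\alpha|K|$, where $\alpha=\alpha(n)>0$. We shall let $h\to0$. Define $r\ll h$ by
\begin{equation}\label{r}
\Phi r^{n-2}=m|B_h|,
\end{equation}
and put $w(x)=\frac m{2n}(|x|^2-h^2)-c(r/h)^{n-2}$. On $I\times B_h(x_i)$ set
$$W(t,x)=\zeta_I(t)\Big[(\phi,y)\Big(\frac tr+\frac{2\pi i}M,\frac{x-x_i}r\Big)
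+\big(w(x-x_i),0\big)\Big],$$
and set $W=0$ elsewhere. By \eqref{r}, $W$ and $\nabla W$ vanish on $\p B_h(x_i)$. So $W$ is
$C^{1,1}$ in $x$ and smooth in $t$. We call $B_{r_0r}(x_i)$ the \emph{core} of the ball. In
the rest of the ball, the square bracket has the form $(\phi_h,0)$ with $\Box\phi_h=m$.

Let $\Gamma=r^{n-2}(r+|x-x_i|)^{1-n}$ on $B_h(x_i)$, and $\Gamma=0$ off $\mathcal B$. For
small $h$ we have $|W|\le C\min(1,h\Gamma)$ and $|\p W|\le C\Gamma$. By \eqref{r},
\begin{equation}\label{gamma}
\int_K\Gamma^2\le Cm|K|,\qquad\int_K\Gamma\le Chm|K| .
\end{equation}
Thus $W$ is bounded and tends to $0$ in $L^1(K)$, uniformly in $t$, while
$\Gamma\rightharpoonup0$ in $L^2(K)$. It follows that
\begin{equation}\label{err2}
\int_K\Big(\Gamma|\p u|+|W|\big(1+|\p u|^2+|\Box u|\big)\Big)dx
\end{equation}
is negligible as $h\to0$. For $j=1$ we use dominated convergence in $t$, and for $j=\infty$
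the compactness of $\{(\p u(t),\Box u(t)):t\in J'\}$ in $L^2\times L^1$. From now on $o(1)$
denotes functions which are negligible as $h\to0$.

For $q\in N$ within half the injectivity radius of $p$, let $\omega(q)$ be the radial
parallel transport of $\omega$. Let $\chi$ be a cut-off supported in that ball and equal to
$1$ near $p$, with derivatives bounded independently of $p$. Define
$$\Psi(q,W)=F_{\omega(q)}(\chi(q)W),\qquad u'=\Psi(u,W),$$
where $\Psi(q,W)=q$ if $\chi(q)=0$. The map $\Psi$ is smooth and $\Psi(q,0)=q$. By Lemma
\ref{chain}, $u'\in\S_j$. We have $|u'-u|\le C|W|$ and
$|\p(u'-u)|\le C(\Gamma+|W||\p u|)$. Together with \eqref{gamma}, \eqref{err2} and
\begin{equation}\label{mass}
\Big|\,m|K|-\int_K|f|\,dx\Big|\le\int_K|f+m\xi|\,dx ,
\end{equation}
this gives the two estimates for $u'-u$. A box with $m>0$ meets $\supp f$, which gives the
assertion on supports.

{\bf Step (iii): the new residual.} Let $\tau_q$ be the residual of
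$(t,x)\mapsto\Psi(q,W(t,x))$ with $q$ frozen. The chain rule and $\Psi(q,0)=q$ give
$$\big|\tau(u')-f-\tau_q|_{q=u}\big|\le C|\p W||\p u|+C|W|\big(|\p u|^2+|\Box u|\big).$$
The integral of the right side over $K$ is $o(1)$.

Suppose first that the box is not switching at time $t$. In a ball but outside its core,
$\Psi(q,W)$ takes values in a geodesic. Hence
\begin{equation}\label{tail}
\tau_q=m\chi(q)\dot\gamma_{\omega(q)}(\chi(q)\phi_h)=m\xi+O\big(m|q-p|+m|W|\big).
\end{equation}
In the core we rescale by $r$. The function $w(r\,\cdot)$ tends to $0$ in $C^2(B_{r_0})$, and
the residual is Lipschitz in $q$. With $\mathcal T=|\tau(F_\omega(\phi,y))|$, we obtain
\begin{equation}\label{core}
r^2|\tau_q|\le\mathcal T\Big(\frac tr+\frac{2\pi i}M,\frac{x-x_i}r\Big)+C|q-p|+o(1).
\end{equation}
The phases $2\pi i/M$ are equally spaced. So after integration over all the cores, the first
term on the right gives a Riemann sum for the cost, uniformly in $t$. Its contribution to
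$\int|\tau_q|$ is
$$Mr^{n-2}\big(\C_\omega+o(1)\big)\le\theta m|\mathcal B|+o(1).$$
For the second term, apply the Poincar\'e inequality to $|u-p|$ on dyadic balls between the
radii $r_0r$ and $h$, and use \eqref{r}. This gives
$$r^{-2}\int_{B_{r_0r}(x_i)}|u-p|\le Cm\int_{B_h(x_i)}|u-p|
+C\int_{B_h(x_i)}\Gamma|\nabla u| .$$
Now write $f=(f+m\xi)-m\xi$. By \eqref{tail}, the term $-m\xi$ is cancelled on $\mathcal B$
outside the cores, and the total volume of the cores tends to $0$. With
$\theta_1=1-\alpha+\alpha\theta<1$ we conclude that
$$\int_K|\tau(u')|\le\theta_1m|K|+C\int_K\big(|f+m\xi|+m|u-p|\big)+o(1).$$

If the box is switching, then $|\tau_q|\le Cr^{-2}$ in the cores. Outside them,
$|\tau_q|\le|\Box(\zeta_I\phi_h)|\le m+C(\zeta_I)\Gamma$. Hence
$$\int_K|\tau(u')|\le Cm|K|+\int_K|f+m\xi|+o(1).$$
Sum over the boxes, using \eqref{mass} and the fact that at most one box is switching. All
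error terms are controlled by \eqref{err1} or are $o(1)$. This proves both bounds for
$\rho_{u'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $J_k=[\frac1{k+1},k+1]$ and $v_0=v$. Obtain $v_k$ and $\eta_k$ from $v_{k-1}$ by
Proposition \ref{step}, with $J=J_k$, $J'=J_{k+1}$ and tolerance $4^{-k}\e'$, where $\e'$ is
small. Each $v_k$ equals $v$ near $t=0$, so it has the same data.

Fix $t>0$, and let $k_0\ge1$ be the first index with $t\in J_{k_0+1}$. The steps before $k_0$
do not change the map at time $t$, and
$$\rho_{v_{k_0}}\le\rho_v+\eta_{k_0},\qquad
\rho_{v_k}\le\theta_1\rho_{v_{k-1}}+\eta_k\quad(k>k_0).$$
Taking square roots and summing, we obtain
$$\sum_{k\ge k_0}\Big(\rho_{v_k}(t)^{1/2}+\|\p(v_k-v_{k-1})(t)\|_2\Big)
\le C\rho_v(t)^{1/2}+\eta(t),\qquad\eta:=C\sum_{k\ge k_0}\eta_k^{1/2}.$$
Here $\|\eta\|_{L^{2j}}\le C\sqrt{\e'}$. By dominated convergence, for every $T$ the
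sequence $\p v_k$ converges in $L^2((0,T)\times\R^n)$, and $\tau(v_k)\to0$ in
$L^1((0,T)\times\R^n)$. Also $\sum\|(v_k-v_{k-1})(t)\|_2\le\e'$. So $v_k$ converges strongly
in $H^1_{\rm loc}$ to an $N$-valued map $u$, and \eqref{weak} passes to the limit with zero
left side. This proves \eqref{main}.

At step $k$ the support of the residual grows by at most $4^{-k}\e'$. Hence $u=v$ outside the
$\e$-neighborhood of $\supp\,\tau(v)$. If $j=\infty$, the series converges locally uniformly
in $t>0$. Moreover $\eta(t)\to0$ as $t\to0$, because then $k_0\to\infty$.
\end{proof}

\section{The proof of Theorem \ref{t1} and Theorem \ref{t2}}\label{s5}

It remains to construct maps in $\S_\infty$ and in $\S_1$ with given data. Both constructions
use a truncated penalization as in \cite{CS,CY}, and neither uses Assumption \ref{as}. The
penalization leaves a residual which is only a measure, so we first show how to make it
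integrable.

\begin{lemma}\label{ac}
Let $D=\Omega$, or let $D=\R^n$ with $\Box$ meaning $\Delta$. Let
$u\in H^1_{\rm loc}(D;N)$ be such that $\tau(u)$ is a finite measure, and let $\e>0$. Then
there is $u':D\to N$ with $\tau(u')\in L^1(D)$ and
$$\|\tau(u')\|\le3\|\tau(u)\|+\e,\qquad\|u'-u\|_{L^\infty(D)}+\|u'-u\|_{H^1(D)}\le\e .$$
If $D=\Omega$ and $u$ has data $(u_0,u_1)$, then so does $u'$.
\end{lemma}
\begin{proof}
It is enough to find, for every $\e>0$, a map $u'$ which equals $u$ outside a compact subset
of $D$, satisfies the second estimate, and satisfies
\begin{equation}\label{acstep}
\|\tau(u')^s\|\le\e,\qquad\|\tau(u')-\tau(u)\|\le2\|\tau(u)^s\|+\e .
\end{equation}
Indeed, we may repeat this step with summable tolerances. The maps then converge in $H^1$, and
the residuals converge in total variation to a measure without singular part.

Write $\tau=\tau(u)$. Choose $\zeta\in C_c^\infty(D;[0,1])$ with
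$\int(1-\zeta)\,d|\tau^s|\le\e/2$. Choose a smooth $T:\R^L\to\R^L$ with compact support and
very small supremum, such that $T(w)=w$ near $0$. Let a subscript $\delta$ denote
mollification in all variables, and put
$$w=\zeta(u_\delta-u),\qquad u'=P(u+T(w)).$$
As $\delta\to0$ we have $w\to0$ and $u'-u\to0$ in $H^1$. Below, $o(1)$ denotes terms whose
total variation tends to $0$, and constants may depend on $T$. We have
$\Box w=\zeta((\Box u)_\delta-\Box u)+o(1)$. Also $DT(w)=I+O(|w|)$ and
$DP(u+T(w))=\Pi(u)+O(|w|)$. Lemma \ref{chain} and \eqref{proj} give
$$\tau(u')=\Pi(u)\big[(1-\zeta)\Box u+\zeta(\Box u)_\delta\big]
+O(|w|)\big(|\Box u|+|\Box u|_\delta\big)+o(1).$$
With $\mathcal K$ a compact neighborhood of $\supp\,\zeta$, the middle term has total
variation at most
$$C\int_{\mathcal K}\Big(|u_\delta(z)-u(z)|
+\frac1{|B_\delta|}\int_{B_\delta(z)}|u_\delta-u|\Big)d|\Box u|(z).$$
This tends to $0$, since $u$ is bounded and $|\Box u|$-almost every $z$ is a Lebesgue point.
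The mollifications of the absolutely continuous part of $\Box u$ converge in $L^1_{\rm loc}$.
Therefore
$$\tau(u')=\tau-\zeta\tau^s+\zeta\Pi(u)(\tau^s)_\delta+o(1),$$
which implies \eqref{acstep} for small $\delta$.
\end{proof}

Fix $\delta\in(0,\delta_0/4)$, depending only on $N$, such that
$|\Pi(q)(q-p)|\ge\frac12|q-p|$ whenever $p,q\in N$ and $|q-p|\le2\delta$.

\begin{lemma}\label{obstacle}
For every $u_0:\R^n\to N$ with $\nabla u_0\in L^2$ there is $g:\R^n\to N$ with
$$|g-u_0|\le2\delta,\qquad\|\nabla g\|_2^2+\|\Delta g\|_1\le C\|\nabla u_0\|_2^2 .$$
\end{lemma}
\begin{proof}
We may assume $\nabla u_0\ne0$. Let $\chi$ be smooth and non-decreasing. We take it to be
zero on $[0,\delta^2]$, positive beyond, and constant on $[4\delta^2,\infty)$. By the direct
method there is a minimizer $g_\e$ of
$$\int_{\R^n}\Big(\tfrac12|\nabla g|^2+\e^{-1}\chi(|g-u_0|^2)\Big)$$
among $N$-valued maps with $g-u_0\in\dot H^1\subset L^{2n/(n-2)}$. The minimum is at most
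$\frac12\|\nabla u_0\|_2^2$. The Euler--Lagrange equation is
$$\tau(g_\e)=\Lambda Z,\qquad Z=\Pi(g_\e)(g_\e-u_0),\qquad
\Lambda=2\e^{-1}\chi'(|g_\e-u_0|^2)\ge0 .$$
The variation $P(g_\e+sZ)$ is admissible, and
$|\nabla Z|\le C(|\nabla g_\e|+|\nabla u_0|)$. Hence
$$\int\Lambda|Z|^2=-\int\nabla g_\e\cdot\nabla Z\le C\|\nabla u_0\|_2^2 .$$
Because the penalty is truncated, $\Lambda$ vanishes unless $\delta\le|g_\e-u_0|\le2\delta$,
and there $|Z|\ge\delta/2$. So $\|\Delta g_\e\|_1\le C\|\nabla u_0\|_2^2$. A weak limit $g$
as $\e\to0$ satisfies $|g-u_0|\le\delta$ and the asserted bounds, with $\Delta g$ a measure.
Now apply Lemma \ref{ac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
{\bf Step (i).} Take $g$ from Lemma \ref{obstacle}. Let $T:\R^L\to\R^L$ be smooth and
compactly supported, with $|T|\le4\delta$ and $T(w)=w$ for $|w|\le3\delta$. Let $w$ solve the
linear problem
$$\Box w=S,\qquad(w,\p_tw)|_{t=0}=(u_0-g,u_1),$$
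where $S\in L^1_tL^2_x\cap C([0,\infty);L^1)$ will be chosen below. Then
$\p w\in C([0,\infty);L^2)$. Put $U=g+T(w)$ and $v=P(U)$. The map $v$ is $N$-valued, and by
Lemma \ref{chain},
$$\Box v=DP(U)\big[\Delta g+DT(w)S+D^2T(w)(\p^\alpha w,\p_\alpha w)\big]
+D^2P(U)(\p^\alpha U,\p_\alpha U).$$
So $v\in\S_\infty$. Since $|u_0-g|\le2\delta$, it has data $(u_0,u_1)$. At $t=0$ the formula
gives $\tau(v)(0)=f_0+\Pi(u_0)S(0)$. Here $f_0$ is tangent to $N$, does not depend on $S$,
and satisfies $\|f_0\|_1\le CE_0$. We choose
$$S(t)=-(1-t)_+\exp(-t|f_0|)f_0 .$$
Then $\|S(t)\|_1\le\|f_0\|_1$ and $\|S(t)\|_2^2\le\|f_0\|_1/t$, so $S$ is admissible. The
linear energy estimate now gives
\begin{equation}\label{sub}
\sup_{t\ge0}\big(E_v(t)+\rho_v(t)\big)\le CE_0,\qquad\rho_v(0)=0 .
\end{equation}

{\bf Step (ii).} Apply Theorem \ref{t3} to $v$ with $j=\infty$ and $\e\le E_0^{1/2}$. By
\eqref{main} and \eqref{sub}, the weak solution $u$ satisfies $E_u\le CE_0$. Also
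$\|\p(u-v)(t)\|_2\to0$ as $t\to0$, so $\p u\in C([0,\infty);L^2)$.

Finally, take $\psi\in C_c^\infty(\Omega;\R^L)$ with $\Pi(v)\psi\not\equiv0$. For small $a$
the maps $P(v+a\psi)$ lie in $\S_\infty$, have the same data and satisfy \eqref{sub}.
Infinitely many of them are distinct. By Theorem \ref{t3}, each is a limit in
$L^\infty_tL^2_x$ of weak solutions with the stated properties. So there are infinitely many
such solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
{\bf Step (i): penalization.} Let $G=\chi(\dist^2(\cdot,N))$, where $\chi$ is smooth and
non-decreasing, $\chi(s)=s$ near $0$, and $\chi$ is constant for $s\ge\delta_0^2$. Let
$\bar\Pi=\psi\,\Pi\circ P$. Here $0\le\psi\le1$ is a cut-off equal to $1$ near $N$ and
supported in $\{\dist(\cdot,N)<\delta_0\}$. Since $\nabla G(p)$ is parallel to $p-P(p)$ in
that set, we have $\bar\Pi\,\nabla G=0$.

The function $\nabla G$ is Lipschitz and vanishes on $N$. So the equation
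$\Box u_k=k\nabla G(u_k)$ has a global solution with data $(u_0,u_1)$, and
$$E_{u_k}(t)+k\int G(u_k(t))\,dx=E_0 .$$
Testing the equation with $\bar\Pi(u_k)\varphi$ removes the penalty:
\begin{equation}\label{tang}
\p^\alpha\big(\bar\Pi(u_k)\p_\alpha u_k\big)=D\bar\Pi(u_k)[\p^\alpha u_k]\p_\alpha u_k .
\end{equation}
Along a subsequence, $u_k$ converges in $L^2_{\rm loc}$, locally uniformly in $t$, to an
$N$-valued map $v$. By \eqref{tang}, $\bar\Pi(u_k)\p_tu_k$ is equicontinuous in $t$ with
values in distributions. So it converges weakly in $L^2$, for every $t$, to a weakly
continuous version of $\p_tv$. This version is tangent to $N$ and equals $u_1$ at $t=0$. Thus
$(v(t),\p_tv(t))$ are data of finite energy for every $t$. The function $E_v$ is lower
semicontinuous, and $E_v\le E_0=E_v(0)$.

For every bounded time interval $I$, weak convergence gives
$$\limsup_k\int_I\|\p(u_k-v)\|_2^2\,dt\le2\int_I(E_0-E_v)\,dt .$$
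Write $\p u_k=\p v+\p(u_k-v)$ on the right of \eqref{tang}. The mixed terms tend to $0$ in
distributions. By \eqref{proj}, we find that $\tau(v)$ is a measure, that $v$ has data
$(u_0,u_1)$, and that
\begin{equation}\label{defect}
|\tau(v)|(I\times\R^n)\le C\int_I(E_0-E_v)\,dt .
\end{equation}

{\bf Step (ii): restarting.} We discard the lost energy from time to time, as in \cite{BFH}.
Fix $\e'>0$, and let $t_1$ be the first time with $E_0-E_v(t)\ge\e'\exp(-t)$. By lower
semicontinuity this time is positive, and it is attained if it is finite. Restart Step (i)
from $(v(t_1),\p_tv(t_1))$, with $E_v(t_1)$ in place of $E_0$, and continue in the same way.
Each restart before time $T$ lowers the energy by at least $\e'\exp(-T)$, so there are
finitely many of them. The concatenation, still called $v$, has $\p_tv$ weakly continuous
across the restarts. Hence no residual is created at those times, and \eqref{defect} gives
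$$E_v\le E_0,\qquad\|\tau(v)\|\le C\e' .$$

{\bf Step (iii).} Lemma \ref{ac} yields $v'\in\S_1$ with the same data, with
$\int_0^\infty\rho_{v'}\,dt\le C\e'$ and $\|\p(v'-v)\|_{L^2(\Omega)}^2\le\e'$. Theorem
\ref{t3} with $j=1$ then gives a weak solution $u$ with
$\|\p(u-v)\|_{L^2(\Omega)}^2\le C\e'$. Take $\eta(t)=\|\p(u-v)(t)\|_2$ and $\e'$ small.
\end{proof}

\end{document}
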